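# The optimal energy gap for non-minimal Yang–Mills fields on the four-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gursky, Kelleher and Streets proved that a non-minimal $\mathrm{SU}(2)$ Yang–Mills connection on $\mathbf S^4$ exceeds the topological energy bound by at least twice the energy of the unit instanton. Using an obstruction to instanton–anti-instanton bubbling, Waldron and Yin improved this by a positive amount depending on the charge. We show that no improvement holds uniformly in the charge: there are non-minimal solutions whose self-dual energy is arbitrarily close to that of a single anti-instanton. They are obtained by min-max, from a family in which a large gas of hyperbolic monopoles surrounds one antimonopole.

## Introduction

Let $A$ be an $\mathrm{SU}(2)$-connection on the round unit sphere $\mathbf S^4$. With the norm $|\xi|^2=-\mathrm{tr}\,\xi^2$ on $\mathfrak{su}(2)$, its energy and its charge $\kappa\in\mathbf Z$ are given by
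$$\mathcal{YM}(A)=\|F_A^+\|_{L^2}^2+\|F_A^-\|_{L^2}^2,\qquad 8\pi^2\kappa=\|F_A^-\|_{L^2}^2-\|F_A^+\|_{L^2}^2 .$$
The bound $\mathcal{YM}\ge 8\pi^2|\kappa|$ is attained exactly by the anti-self-dual (ASD) and self-dual (SD) connections, which we call instantons and anti-instantons. A Yang–Mills connection which is neither is *non-minimal*. The first examples are due to Sibner, Sibner and Uhlenbeck [SSU89] and to Sadun and Segert [SS92].

A basic question is how close to the minimum such a solution can be. Gursky, Kelleher and Streets [GKS18] proved that every non-minimal solution satisfies
$$\mathcal{YM}(A)-8\pi^2|\kappa|=2\min\big(\|F_A^+\|_{L^2}^2,\|F_A^-\|_{L^2}^2\big)\ \ge\ 16\pi^2. \tag{0.1}$$
Equality corresponds to an ideal configuration, in which one unit anti-instanton is attached to an instanton. Whether true solutions can approach it is therefore a question about bubbling.

The known answers are all negative. Yin [Yin23] found Pohozaev identities relating a bubble to the weak limit, and deduced that a unit anti-instanton cannot bubble off a unit instanton. Gauvrit [Gau26] extended these identities to arbitrary metrics. Waldron and Yin [WY26, Theorem 1.2] excluded every bubble tree on $\mathbf S^4$ made of one unit anti-instanton and any non-empty collection of instantons. They deduced [WY26, Corollary 1.3] that, for each $\kappa$,
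$$\varepsilon_\kappa:=\inf\big\{\mathcal{YM}(A)-8\pi^2(|\kappa|+2)\ :\ A\text{ non-minimal of charge }\kappa\big\}>0 .$$

These arguments use compactness at fixed charge. They leave open whether the obstruction has a uniform strength, that is, whether the constant in (0.1) can be raised. Our main result is that it cannot.

**Theorem 0.1.** *For every $\varepsilon>0$ there is a smooth non-minimal $\mathrm{SU}(2)$ Yang–Mills connection $A$ on the round $\mathbf S^4$ such that*
$$\|F_A^+\|_{L^2}^2<8\pi^2+\varepsilon .$$

Together with [GKS18] and [WY26], this determines the gap.

**Corollary 0.2.** *The infimum of $\mathcal{YM}(A)-8\pi^2|\kappa|$ over all non-minimal $\mathrm{SU}(2)$ Yang–Mills connections on $\mathbf S^4$ is $16\pi^2$, and it is not attained. Moreover $\liminf_{\kappa\to\infty}\varepsilon_\kappa=0$.*

It also shows that a unit anti-instanton does appear in the limit, once the number of instantons may grow.

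**Corollary 0.3.** *There are non-minimal Yang–Mills connections $A_i$ on $\mathbf S^4$ such that $\|F^-_{A_i}\|_{L^2}\to\infty$, while $|F^+_{A_i}|^2$ converges in $L^1$ to the energy density of the standard unit anti-instanton.*

We do not prescribe the charges of these solutions, and we obtain no rate in Corollary 0.2.

Here is the idea. Connections invariant under the rotations about a two-sphere are monopole fields on $\mathbf H^3$ [Ati87]. They have a mass $m$, and an antimonopole costs $16\pi^2m$ of self-dual energy. The unit anti-instanton has mass $1/2$. We work with $m=3/2$, so that it does not belong to our class of connections and cannot bubble off.

A gas of monopoles lowers the effective mass in the region that it surrounds, at no cost in self-dual energy. The non-abelian tail of a monopole decays like $e^{-(2m+1)r}$, while volume grows like $e^{2r}$. For this reason the gas can be built as long as the effective mass stays above $1/2$. An antimonopole placed inside then costs little more than $8\pi^2$. Finally, rotating the phases of all the monopoles gives a torus of connections. The index bundle of the Dirac operator prevents this torus from being deformed to connections with small $F^+$.

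Several ingredients have earlier sources. Min-max over the phase of a monopole–antimonopole pair is due to Taubes [Tau82], and was used on $\mathbf H^3$ in [SSU89]. Gluing distant monopoles goes back to [JT80], and our Green's function norm is adapted from Taubes' gluing theory, see [Tau89]. The lowering of the Higgs field inside a shell of monopoles is the magnetic bag effect [Bol06, BHS15]. Dirac index bundles were used to detect homology of spaces of instantons and monopoles in [AJ78, CJ93]. The main new analytic point is a gluing estimate which is uniform in the number of monopoles, down to the critical mass.

**Organisation of the paper.** Section 1 recalls the reduction to $\mathbf H^3$ and describes the insertion of a monopole core. Section 2 constructs the gas. In Section 3 we add the antimonopole, establish the topological obstruction and prove Theorem 0.1. Section 4 contains the corollaries. Two technical lemmas are proved in the appendix.

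**Miscellaneous notations.**

- $\sigma=\mathrm{diag}(i,-i)$, and $\Delta=\mathrm d^*\mathrm d\ge0$.
- $\mathrm B(x,R)$ is a ball of $\mathbf H^3$, and $r_x$ is the distance to $x$.
- Constants $C$ are universal unless they carry a subscript.

## 1. Invariant connections and hyperbolic monopoles

### 1.1. Dimensional reduction

View $\mathbf S^4$ in $\mathbf R^3\times\mathbf C$, rotate the second factor by the angle $\theta$, and let $\mathbf S^2$ be the fixed sphere. Then $\mathbf S^4\setminus\mathbf S^2=\mathbf H^3\times\mathbf S^1$, and the round metric is
$$\varrho^2(g_{\mathbf H^3}+\mathrm d\theta^2),\qquad \varrho=1/\cosh r_o,\qquad |\mathrm d\log\varrho|\le1,$$
where $o$ is the origin. The action lifts to spinors as an action of $\mathbb T=\mathbf R/4\pi\mathbf Z$.

A pair $(A,\Phi)$ on $\mathbf H^3$, made of a connection and a section of the adjoint bundle, defines the invariant connection $A+\Phi\,\mathrm d\theta$. We choose the orientation so that
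$$\|F^+\|_{L^2}^2=\pi\int_{\mathbf H^3}|\mathfrak B(A,\Phi)|^2,\qquad \mathfrak B(A,\Phi)=F_A-\star\,\mathrm d_A\Phi .$$

An *abelian pair* is given by a line bundle $L$, a connection of curvature $i\beta$ and a function $V$. It defines a pair on $L\oplus L^{-1}$ with $\Phi=V\sigma$ and $\mathfrak B=(\beta-\star\mathrm dV)\sigma$. The *vacuum of mass $m$* is the trivial abelian pair with $V=m$. Set
$$G_x=\frac1{e^{2r_x}-1},\qquad \beta_x=-\star\mathrm dG_x .$$
The function $G_x$ is harmonic away from $x$, and $\beta_x$ has flux $2\pi$. The *Dirac pair* $\mathcal D_{x,m}$ is the abelian pair on $\mathbf H^3\setminus\{x\}$ with $\beta=\beta_x$ and $V=m-G_x$.

**Lemma 1.1.** *Let $\mathcal P\subset\mathbf H^3$ be finite. Consider a smooth pair which, outside a compact set, is abelian with $\beta=\sum_{\mathcal P}\beta_x$ and $V=\frac32-\sum_{\mathcal P}G_x$. It defines a smooth invariant connection on a $\mathbb T$-equivariant $\mathrm{SU}(2)$-bundle $E\to\mathbf S^4$. Over $\mathbf S^2$ we have $E=L\oplus L^{-1}$, where $|\deg L|=\#\mathcal P$ and $\mathbb T$ acts on the two factors by $e^{\pm3i\theta/2}$.*

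*Proof.* Pull the bundle back to $\mathbf H^3\times\mathbf S^1$ and tensor it with the flat real line bundle of holonomy $-1$. Near infinity, the antiperiodic gauge transformation $\exp(3\theta\sigma/2)$ removes this twist and replaces $V$ by $V-\frac32$.

In the half-space model $\{(z,y):y>0\}$, the coordinates $(z,ye^{i\theta})$ are stereographic on $\mathbf S^4$. For $x=(\zeta,t)$ we have
$$\cosh r_x=\frac{|z-\zeta|^2+y^2+t^2}{2yt}. \tag{1.1}$$
Hence $G_x$ is $y^2$ times a smooth function of $(z,y^2)$, and $G_x\,\mathrm d\theta$ is smooth across $\mathbf S^2$. The form $\beta_x-\mathrm dG_x\wedge\mathrm d\theta$ is twice the ASD part of $-\mathrm d(G_x\mathrm d\theta)$, so $\beta_x$ is smooth there too. The pulled-back connection on $L$ thus has smooth curvature and trivial holonomy along the orbits, so it extends across $\mathbf S^2$. ∎

### 1.2. Inserting a core

The unit monopole of mass $m$ centred at $x$ is explicit [Cha86]. Put $c=2m+1$ and
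$$V_m(r)=\tfrac12(c\coth cr-\coth r),\qquad K_m(r)=\frac{c\sinh r}{\sinh cr}.$$
Away from $x$, the monopole is gauge equivalent to
$$\mathcal D_{x,m}+\Theta_m,\qquad \Theta_m=\big(K_m\varpi,\ (V_m-m+G_x)\sigma\big),$$
where $\varpi$ is an off-diagonal, spherically symmetric 1-form of norm $\mathrm{const}/\sinh r_x$. It solves $\mathfrak B=0$ and has energy $16\pi^2m$. At the centre, the values of its curvature span $\mathfrak{su}(2)$. Uniformly for $m\in[\frac12,\frac32]$,
$$|\Theta_m|+|\nabla\Theta_m|\le Ce^{-(2m+1)r_x}\qquad(r_x\ge1). \tag{1.2}$$

Suppose that an abelian pair has the form $\mathcal D_{x,m}+(b,v)\sigma$ on $\mathrm B(x,R+1)\setminus\{x\}$, where $R\ge2$, the 1-form $b$ and the function $v$ are smooth on the ball, and $\|(b,v)\|_{C^1}\le1$. Let $\chi$ be a cut-off equal to $1$ for $r_x\le R$ and to $0$ for $r_x\ge R+1$. *Inserting a core of mass $m$, radius $R$ and phase $\phi$* means replacing the pair by
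$$\mathcal D_{x,m}+\chi\,\mathrm{Ad}_{\exp(\phi\sigma/2)}\Theta_m+(1-\chi)(b,v)\sigma .$$
On $\mathrm B(x,R)$ the new pair is isomorphic to the monopole, so it extends across $x$. By (1.2),
$$|\mathfrak B|\le C\big(e^{-(2m+1)R}+\|(b,v)\|_{C^1}\big)\qquad (R\le r_x\le R+1). \tag{1.3}$$
An *anti-core* is the mirror image of a core under a reflection of $\mathbf H^3$.

Suppose that cores are inserted at $x_1,\dots,x_N$, and let their phases vary in $\mathbf T=(\mathbf R/2\pi\mathbf Z)^N$. We obtain a family of connections on the following bundle $\mathcal E\to\mathbf S^4\times\mathbf T$. Let $E$ be the bundle at $\phi=0$, let $\Omega_j=\mathrm B(x_j,1)\times\mathbf S^1$, and let $\lambda_j\to\mathbf T$ be the Möbius line bundle of the $j$-th circle. Then
$$\mathcal E=E\ \text{ outside }\textstyle\bigcup_j\Omega_j,\qquad \mathcal E=E\otimes\lambda_j\ \text{ over }\Omega_j, \tag{1.4}$$
glued along $\partial\Omega_j$ by $\exp(\phi_j\sigma/2)$. This is consistent because $\exp(\pi\sigma)=-1$.

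## 2. A gas of monopoles

In this section we fix $\delta\in(0,\frac14)$ and put $\mu=\frac12+\delta$. We also fix concentric balls $U_0\Subset U_1\Subset U_2\Subset U_3$ in $\mathbf H^3$.

### 2.1. Placing the monopoles

**Lemma 2.1.** *For all $D\ge2$ and $\tau>0$, there are a finite set $\mathcal P\subset\mathbf H^3$ and masses $m_x\in[\mu,\frac32]$, $x\in\mathcal P$, with the following properties. The balls $\mathrm B(x,D+2)$ and $U_3$ are pairwise disjoint, and $V=\frac32-\sum_{\mathcal P}G_x$ satisfies*
$$|V+G_x-m_x|\le\tau\ \text{ on }\mathrm B(x,D+2),\qquad |V-\mu|\le\tau\ \text{ on }U_3 .$$

*Proof.* Work in the half-space model. For a large integer $n$, define $s$ by $\pi/s^2=(1-\delta)/n$. A *layer* is a set
$$\Lambda(t,\rho)=\{(\zeta,t):\zeta\in st\,\mathbf Z^2,\ |\zeta|\le\rho\}.$$
By (1.1), two points of a layer whose lattice coordinates differ by $k\in\mathbf Z^2$ are at distance at least $\log(s^2|k|^2)$. So for $n$ large the balls $\mathrm B(x,D+2)$ of a layer are disjoint. On each of them, the other points of the layer contribute at most
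$$C_D\sum_{k\ne0}s^{-4}|k|^{-4}\le\tau/3$$
to the potential. Fix such an $n$.

As $t\to0$, formula (1.1) gives a Riemann sum:
$$\sum_{x\in\Lambda(t,\rho)}G_x(z,y)\longrightarrow\frac1{s^2}\int_{|\zeta|\le\rho}\frac{y^2\,\mathrm d\zeta}{(|z-\zeta|^2+y^2)^2}.$$
The right-hand side tends to $\pi/s^2$ as $\rho\to\infty$. Both limits are locally uniform in $\mathbf H^3$.

Choose layers $\Lambda_1,\dots,\Lambda_n$ successively. Let $\mathcal K_l$ be the union of $U_3$ and of the balls of the layers before $\Lambda_l$. Taking $\rho_l$ large and then $t_l$ small, we arrange that:

- the balls of $\Lambda_l$ avoid $\mathcal K_l$;
- the potential of $\Lambda_l$ is within $\tau/3n$ of $(1-\delta)/n$ on $\mathcal K_l$;
- the earlier layers contribute at most $\tau/3$ on the balls of $\Lambda_l$.

Take $\mathcal P=\bigcup_l\Lambda_l$, and $m_x=\frac32-(n-l)(1-\delta)/n$ for $x\in\Lambda_l$. ∎

Consider the abelian pair with this $V$ and with $\beta=\star\mathrm dV$. On $\mathrm B(x,D+1)$ it has the form $\mathcal D_{x,m_x}+(b,v)\sigma$, where $v=V+G_x-m_x$ is harmonic and $b$ is a primitive of $\star\mathrm dv$. On $U_2$ it is likewise the vacuum of mass $\mu$ plus a term $(b,v)\sigma$. By interior estimates for harmonic functions, we can choose $\tau$ so small that $\|(b,v)\|_{C^1}\le e^{-3D}$ in all these cases.

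Insert at each $x\in\mathcal P$ a core of mass $m_x$, radius $D$ and arbitrary phase. By Lemma 1.1 we obtain invariant connections $\mathbf A$ on $\mathbf S^4$, depending on the phases. By (1.3), $F^+_{\mathbf A}$ is supported in the shells $\{D\le r_x\le D+1\}$, and in the round metric
$$|F^+_{\mathbf A}|\le C\varrho^{-2}e^{-(2+2\delta)D}. \tag{2.1}$$
There are far too many shells for this error to be small in $L^2$. We remove it by working in another norm.

### 2.2. A uniform linear estimate

Let $c_0\in(0,1]$ be a small universal constant, fixed below. On $\mathbf S^4$ define
$$W=c_0\,\varrho^{-2}\sum_{x\in\mathcal P}\mathbf 1_{\{r_x\le1\}},\qquad \mathcal L=\Delta+2+W,\qquad \|f\|_*=\sup_{\mathbf S^4}\mathcal L^{-1}|f| .$$
The operator $\mathcal L^{-1}$ has a positive symmetric kernel. By conformal covariance, for a function $g$ on $\mathbf H^3$,
$$(\Delta_{\mathbf S^4}+2)(g/\varrho)=\varrho^{-3}(\Delta_{\mathbf H^3}-1)g . \tag{2.2}$$
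For a smooth invariant self-dual 2-form $u$ with values in the adjoint bundle, set
$$Pu=\nabla_{\mathbf A}^*\nabla_{\mathbf A}u+4u,\qquad \|u\|_X=\|u\|_{L^\infty}+\big\||\nabla_{\mathbf A}u|^2\big\|_*^{1/2}.$$

**Lemma 2.2.** *If $c_0$ is small enough, then $\|u\|_X\le C\|Pu\|_*$. The constant does not depend on $D$, on $\mathcal P$ or on the phases.*

*Proof.* We first claim that
$$\mathcal L^{-1}(W|u|^2)\le\mathcal L^{-1}(|\nabla u|^2). \tag{2.3}$$
Both sides are invariant functions. So it is enough to prove $\int\varphi W|u|^2\le\int\varphi|\nabla u|^2$ whenever $\varphi=\mathcal L^{-1}f$ with $f\ge0$ smooth and invariant.

By (2.2), $\varrho\varphi$ is a non-negative supersolution on $\mathbf H^3$ of the operator $\Delta-1+\varrho^2W$, whose potential is bounded by $1$. The weak Harnack inequality in dimension three [GT01, Theorem 8.18] gives
$$\|\varphi\|_{L^2(\mathrm B(x,1))}\le C\inf_{\mathrm B(x,1)}\varphi .$$
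Let $\Omega=\mathrm B(x,1)\times\mathbf S^1$, with the round metric multiplied by $\varrho(x)^{-2}$. In this metric, the Sobolev inequality and Lemma A.1 give
$$\int_\Omega\varphi|u|^2\le\|\varphi\|_{L^2(\Omega)}\|u\|^2_{L^4(\Omega)}\le C\,\inf_\Omega\varphi\int_\Omega|\nabla u|^2\le C\int_\Omega\varphi|\nabla u|^2 .$$
Scale back and sum over $x\in\mathcal P$. This proves (2.3) for $c_0$ small.

Next, $\frac12\Delta|u|^2=\langle u,\nabla^*\nabla u\rangle-|\nabla u|^2$. Therefore
$$\tfrac12\mathcal L|u|^2+|\nabla u|^2\le|u|\,|Pu|+\tfrac12W|u|^2 .$$
Applying $\mathcal L^{-1}$ and using (2.3), we get
$$\tfrac12|u|^2+\tfrac12\mathcal L^{-1}|\nabla u|^2\le\|u\|_{L^\infty}\|Pu\|_* ,$$
which implies the lemma. ∎

The next estimate is where the condition $m_x>1/2$ is needed. Put $\eta=De^{-2\delta D}$, which tends to $0$ as $D\to\infty$.

**Lemma 2.3.** $\|F^+_{\mathbf A}\|_*\le C\eta$.

*Proof.* We construct a barrier. Let $\eta_0=C_1e^{-2\delta D}$, and define the $C^{1,1}$ function
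$$k(r)=\eta_0\cdot\begin{cases} r-\frac12(D+\frac12)(3r-r^3), & 0\le r\le1,\\ r-D-\frac12, & 1\le r\le D,\\ -\frac12(D+1-r)^2, & D\le r\le D+1,\\ 0, & r\ge D+1.\end{cases}$$
Set
$$\psi=M+\sum_{x\in\mathcal P}\frac{\varrho(x)}{\varrho}\,\frac{k(r_x)}{\sinh r_x},\qquad M=C_2D\eta_0 .$$
The terms of the sum have disjoint supports. Since $\varrho(x)/\varrho\le e^{r_x}$, each is bounded by $CD\eta_0$. Hence $M/2\le\psi\le2M$ if $C_2$ is large.

We have $(\Delta_{\mathbf H^3}-1)(k/\sinh r)=-k''/\sinh r$. By (2.2), on $\mathrm B(x,D+1)$,
$$\mathcal L\psi\ \ge\ -\frac{\varrho(x)}{\varrho^3}\,\frac{k''(r_x)}{\sinh r_x}+W\psi .$$
There are three cases.

- On the shell, $-k''=\eta_0$ and $\varrho(x)/(\varrho\sinh r_x)\ge e^{-2D-2}$. By (2.1), $\mathcal L\psi\ge|F^+_{\mathbf A}|$ if $C_1$ is large.
- For $r_x\le1$ we have $k''=3\eta_0(D+\frac12)r$. So $\mathcal L\psi\ge\varrho^{-2}(c_0M/2-CD\eta_0)\ge0$ if $C_2$ is large.
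- Elsewhere $\mathcal L\psi=2M\ge0$.

Thus $\mathcal L\psi\ge|F^+_{\mathbf A}|$ on $\mathbf S^4$, and $\mathcal L^{-1}|F^+_{\mathbf A}|\le\psi\le C\eta$. ∎

### 2.3. Removing the error

**Proposition 2.4.** *If $D$ is large enough, there are smooth invariant 1-forms $a$, depending continuously on the phases, such that*
$$\|F^+_{\mathbf A+a}\|_{L^2(\mathbf S^4)}\le\eta,\qquad \|a\|_{L^4(U_1\times\mathbf S^1)}\le C_U\,\eta .$$
*The constant $C_U$ depends only on the balls $U_j$.*

*Proof.* We take $a=\mathrm d_{\mathbf A}^*u$. By the Weitzenböck formula on $\mathbf S^4$,
$$2F^+_{\mathbf A+a}=Pu+N(u),\qquad N(u)=2F^+_{\mathbf A}+\{F^+_{\mathbf A},u\}+2(\mathrm d_{\mathbf A}^*u\wedge\mathrm d_{\mathbf A}^*u)^+,$$
where $\{\cdot,\cdot\}$ is a pointwise bilinear map. Lemma 2.3 and the Cauchy–Schwarz inequality for the kernel of $\mathcal L^{-1}$ give
$$\|N(0)\|_*\le C\eta,\qquad \|N(u)-N(u')\|_*\le C(\eta+\|u\|_X+\|u'\|_X)\|u-u'\|_X .$$
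Define $u_0=0$ and $u_{n+1}=-P^{-1}N(u_n)$. These forms are smooth, invariant and continuous in the phases. If $\eta$ is small, Lemma 2.2 shows that
$$\|u_n\|_X\le C\eta,\qquad \|u_{n+1}-u_n\|_X\le 2^{-n}.$$

We now allow constants $C_{\mathbf A}$ which depend on the gas, but not on $n$ or on the phases. By Lemma A.2(i),
$$\|\nabla^2u_{n+1}\|_{L^2}\le C\|\nabla u_n\|^2_{L^4}+C_{\mathbf A}\le C\eta\,\|\nabla^2u_n\|_{L^2}+C_{\mathbf A}.$$
Since $C$ is universal, $\|\nabla^2u_n\|_{L^2}$ is bounded when $\eta$ is small. Lemma A.2(i) then gives $\|\nabla(u_n-u_{n-1})\|_{L^4}\to0$. Consequently
$$2F^+_{\mathbf A+\mathrm d^*_{\mathbf A}u_n}=N(u_n)-N(u_{n-1})\longrightarrow0\quad\text{in }L^2,$$
uniformly in the phases. Fix $n$ large enough for the first inequality of the proposition, and put $u=u_n$.

On $U_2\times\mathbf S^1$, the connection $\mathbf A$ is ASD and has uniformly bounded coefficients in $C^1$. There we have
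$$|\nabla^*\nabla u|\le C|\nabla u|^2+2|F^+_{\mathbf A+a}|+4|u| .$$
The second inequality follows from Lemma A.2(ii). ∎

## 3. Proof of the main theorem

### 3.1. The test family

We first construct a compactly supported monopole–antimonopole pair.

**Lemma 3.1.** *Let $\mu=\frac12+\delta$. There are a ball $U_0\subset\mathbf H^3$ and a circle of pairs with the following properties. They are obtained from one abelian pair by inserting a core of variable phase at a point $p$ and an anti-core at a point $q$. They equal the vacuum of mass $\mu$ outside $U_0$, and*
$$\|F^+\|^2_{L^2}\le16\pi^2\mu+\delta .$$

*Proof.* We choose a large $R$, then points $p,q$ far apart, then a large $\ell$.

The form $\beta_p-\beta_q$ has total flux zero. In the Klein model it is smooth up to the boundary, because $\beta_x$ is the pull-back of an area form by the radial projection from $x$. Outside a large ball it therefore has a primitive $\alpha$ with $|\alpha|\le C_{p,q}e^{-r_o}$.

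Let $\zeta$ equal $1$ for $r_o\le\ell$ and $0$ for $r_o\ge2\ell$, with $|\mathrm d\zeta|\le2/\ell$. Consider the abelian pair with
$$V=\mu-\zeta(G_p+G_q),\qquad \beta=\begin{cases}\beta_p-\beta_q,& r_o\le\ell,\\ \mathrm d(\zeta\alpha),& r_o\ge\ell .\end{cases}$$
For $r_o\ge2\ell$ it is flat on a simply connected set, hence isomorphic to the vacuum. Insert a core at $p$ and an anti-core at $q$, both of mass $\mu$ and radius $R$. If $p$ and $q$ are far enough apart, the terms $(b,v)$ at both points have $C^1$ norm at most $e^{-2R}$.

We estimate $\pi\int|\mathfrak B|^2$ region by region.

- The ball $\mathrm B(p,R)$ contributes $0$, and $\mathrm B(q,R)$ contributes at most $16\pi^2\mu$.
- On the two shells, and hence on a set of volume at most $Ce^{2R}$, we have $|\mathfrak B|\le Ce^{-2R}$. On the rest of $\{r_o\le\ell\}$ we have $\mathfrak B=-2\beta_q\sigma$. Together these contribute at most $Ce^{-2R}$.
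- On $\{\ell\le r_o\le2\ell\}$ we have $|\mathfrak B|\le C_{p,q}(e^{-2r_o}+\ell^{-1}e^{-r_o})$. This contributes at most $C_{p,q}/\ell$.

The lemma follows, with $U_0=\mathrm B(o,2\ell+1)$. ∎

Apply Section 2 with this ball $U_0$, and write $K=\#\mathcal P$. On $U_2\times\mathbf S^1$, the connection $\mathbf A+a$ is the vacuum of mass $\mu$ plus the 1-form $\gamma=(b+v\,\mathrm d\theta)\sigma+a$. We have $\|\gamma\|_{L^4(U_1\times\mathbf S^1)}\le C_U\eta$.

Take a cut-off $\chi$ supported in $U_1$ and equal to $1$ near $\overline{U_0}$, and replace $\gamma$ by $(1-\chi)\gamma$. The self-dual curvature becomes
$$(1-\chi)F^+_{\mathbf A+a}-(\mathrm d\chi\wedge\gamma)^+-\chi(1-\chi)(\gamma\wedge\gamma)^+,$$
whose $L^2$ norm is at most $C_U\eta$. The connection is now the vacuum on $U_0$, where we replace it by the pair of Lemma 3.1. The balls $U_j$ were fixed before $D$, so we can take $D$ large and obtain the following.

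**Proposition 3.2.** *For every $\delta\in(0,\frac14)$ there are an integer $K$ and a continuous family $(A_\phi)_{\phi\in\mathbf T}$ of smooth invariant connections, where $\mathbf T=(\mathbf R/2\pi\mathbf Z)^{K+1}$, such that*
$$\|F^+_{A_\phi}\|^2_{L^2}\le16\pi^2\mu+2\delta\le8\pi^2+160\,\delta .$$
*The family lives on the bundle $\mathcal E$ of (1.4), with $K+1$ cores located at $\mathcal P\cup\{p\}$. The line bundle $L$ over $\mathbf S^2$ is the one of Lemma 1.1, with $|\deg L|=K$.*

### 3.2. The topological obstruction

There is one more phase than the net magnetic charge. This is the source of the obstruction.

**Proposition 3.3.** *There is a universal $\epsilon_0>0$ such that every continuous family of invariant connections on $\mathcal E$ has a member with $\|F^+\|^2_{L^2}\ge\epsilon_0$.*

*Proof.* Let $\mathcal F\to\mathbf S^4\times\mathbf T$ be a $\mathbb T$-equivariant quaternionic bundle, with a family of invariant connections. The spinor bundles $S^\pm$ are quaternionic, so the Dirac operators from $S^-\otimes\mathcal F$ to $S^+\otimes\mathcal F$ are real. Restricting them to invariant sections gives a family of real Fredholm operators. Its index
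$$\mathrm{Ind}(\mathcal F)\in KO(\mathbf T)$$
depends only on $\mathcal F$ and is additive under direct sums [AS71].

*The rank.* Let $E$ be as in Lemma 1.1, with $|\deg L|=K$. The normal bundle of $\mathbf S^2$ is trivial. With $z=e^{i\theta}$, the fixed point formula [AS68] gives the character of the index as
$$\pm K\,\frac{z^{3/2}-z^{-3/2}}{z^{1/2}-z^{-1/2}}=\pm K\,(z+1+z^{-1}).$$
The sign is $+$. Indeed, the formula is linear in $\deg L$, and the unit monopole is ASD, so it has no positive harmonic spinor. The invariant part of the index is therefore $K$.

*The class.* By (1.4), $[\mathcal E]-[E]$ is a sum of $K+1$ difference classes, supported in the disjoint solid tori $\Omega_j$. The $j$-th class is defined by the triple $(E\otimes\lambda_j,\,E,\,\exp(\phi_j\sigma/2))$ over $(\Omega_j,\partial\Omega_j)$. This triple only involves the bundle of a unit monopole over a unit ball. The balls are related by isometries of $\mathbf H^3$, which extend to equivariant diffeomorphisms of $\mathbf S^4$ and are isotopic to the identity through such maps.

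The $j$-th class therefore equals $[\mathcal E']-[E']$, where $E'$ is the bundle of a single monopole of mass $\frac32$, and $\mathcal E'$ is its family with phase $\phi_j$. For a single monopole, $\exp(\phi_j\sigma/2)$ extends over the whole exterior of the core. Hence $\mathcal E'\cong E'\otimes\lambda_j$. Since $\mathrm{Ind}(E')=1$, we obtain
$$\mathrm{Ind}(\mathcal E)=K+\sum_{j=1}^{K+1}(\lambda_j-1),\qquad w_{K+1}\big(\mathrm{Ind}(\mathcal E)\big)=\prod_{j=1}^{K+1}w_1(\lambda_j)\ne0 .$$

If all the operators of a family were surjective, their kernels would form a real bundle of rank $K$ representing $\mathrm{Ind}(\mathcal E)$. Then $w_{K+1}$ would vanish. So some member of the family has a non-zero positive harmonic spinor $s$. The Sobolev and Kato inequalities and the Lichnerowicz formula give
$$\|s\|^2_{L^4}\le C\int\big(|\nabla s|^2+3|s|^2\big)\le C\|F^+\|_{L^2}\|s\|^2_{L^4},$$
which proves the proposition. ∎

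### 3.3. The Yang–Mills flow

We use two facts about the flow $\partial_tA=-\mathrm d_A^*F_A$ on a closed four-manifold.

1. Smooth initial data give a smooth solution for all $t\ge0$ [Str94], [Wal19, Corollary 1.2]. By the DeTurck trick it is unique and depends continuously on the data on compact time intervals. In particular, the flow preserves invariance.
2. Let $t_i\to\infty$. Suppose that $A(t_i)$ has energy below a universal constant on a small ball of radius $R_i$. Then, on the ball of half the radius, $R_i^{2+k}|\nabla^kF|$ is bounded and $R_i^{3+k}|\nabla^k\mathrm d^*F|\to0$ for every $k$ [Wal19, Lemma 3.2].

*Proof of Theorem 0.1.* Choose $\delta$ so that $c:=8\pi^2+160\,\delta<\min(8\pi^2+\varepsilon,16\pi^2)$, and flow the family of Proposition 3.2. Since $\mathcal{YM}=8\pi^2\kappa+2\|F^+\|^2_{L^2}$, the self-dual energy is non-increasing. The sets
$$\{\phi\in\mathbf T:\ \|F^+_{A_\phi(t)}\|^2_{L^2}\ge\epsilon_0\}$$
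are compact and decreasing in $t$, and they are non-empty by Proposition 3.3. So there is one invariant trajectory with $\epsilon_0\le\|F^+_{A(t)}\|^2_{L^2}\le c$ for all $t$. Choose $t_i\to\infty$ such that $A_i=A(t_i)$ satisfies $\|\mathrm d_{A_i}^*F_{A_i}\|_{L^2}\to0$.

*Step 1: choice of scale.* We have $\mathrm d_A^*F_A^+=\frac12\mathrm d_A^*F_A$. The Weitzenböck formula and the Sobolev inequality give a constant $\epsilon_1\in(0,\epsilon_0)$ with the following property. If $\int|F^+|^2\le\epsilon_1$ on the support of a cut-off $\zeta$, then
$$\|\zeta F^+\|^2_{L^4}\le C\|\mathrm d^*F\|^2_{L^2}+C\int|\mathrm d\zeta|^2|F^+|^2 . \tag{3.1}$$
Let $r_i$ be the least radius of a ball of $\mathbf S^4$ on which $\int|F^+_{A_i}|^2=\epsilon_1$, and let $p_i$ be the centre of such a ball.

If $r_i$ stays away from $0$ along a subsequence, we do not rescale. Otherwise $r_i\to0$, and $\mathrm{dist}(p_i,\mathbf S^2)/r_i$ is bounded. Indeed, if it were not, the rotations would produce arbitrarily many disjoint balls of energy at least $\epsilon_1$. In this case we rescale by $r_i^{-1}$ in normal coordinates at the point of $\mathbf S^2$ nearest to $p_i$. The fixed sphere then becomes a plane.

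*Step 2: the limit.* By the second fact above and Uhlenbeck's gauge theorem [Uhl82a], a subsequence converges smoothly, up to gauge and away from finitely many points, to a Yang–Mills connection $B$ of finite energy. By conformal invariance and the removal of singularities [Uhl82b], $B$ extends to a smooth Yang–Mills connection on $\mathbf S^4$.

By (3.1) and the choice of $r_i$, the rescaled self-dual curvatures are bounded in $L^4_{\mathrm{loc}}$. Hence no self-dual energy is lost at the singular points, and
$$\epsilon_1\le\|F_B^+\|^2_{L^2}\le c .$$
In particular, $B$ is not ASD.

*Step 3: $B$ is not SD.* At a point of $\mathbf S^2$, the circle acts on $\Lambda^2$ with weights $0,\pm1$. It acts on the off-diagonal part of the adjoint bundle with weights $\pm3$. The curvature of an invariant connection is therefore diagonal along $\mathbf S^2$, and its values commute with one another. This passes to the limit at the regular points of the fixed sphere or plane.

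If $B$ were SD, it would have charge $-1$, because $0<\|F^+_B\|^2_{L^2}<16\pi^2$. It would then be a conformal image of the standard anti-instanton [AHS78]. But the curvature of that connection spans $\mathfrak{su}(2)$ at every point, a contradiction.

Thus $B$ is non-minimal, and $\|F_B^+\|^2_{L^2}\le c<8\pi^2+\varepsilon$. ∎

## 4. Consequences for the bubbling obstruction

Let $A_i$ be non-minimal solutions given by Theorem 0.1 with $\varepsilon\to0$, and let $\kappa_i$ be their charges. By (0.1), $\|F^+_{A_i}\|^2_{L^2}\to8\pi^2$ and $\|F^-_{A_i}\|^2_{L^2}\ge8\pi^2$. So $\kappa_i\ge0$ for $i$ large.

*Proof of Corollary 0.2.* We have
$$\mathcal{YM}(A_i)-8\pi^2\kappa_i=2\|F^+_{A_i}\|^2_{L^2}\longrightarrow16\pi^2 .$$
With (0.1), this gives the value of the infimum and shows that $\varepsilon_{\kappa_i}\to0$. Each $\varepsilon_\kappa$ is positive by [WY26, Corollary 1.3]. So the infimum is not attained, and $\kappa_i\to\infty$. ∎

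*Proof of Corollary 0.3.* Since $\kappa_i\to\infty$, we have $\|F^-_{A_i}\|_{L^2}\to\infty$. Put $f_i=|F^+_{A_i}|^{1/2}$.

We use the inequality underlying [GKS18]. It follows from the Weitzenböck formula, the refined Kato inequality $|\nabla F^+|^2\ge\frac32|\mathrm d|F^+||^2$ and the sharp bound on the cubic term. It reads
$$\int_{\mathbf S^4}\big(|\mathrm df_i|^2+2f_i^2\big)\le\frac2{\sqrt3}\int_{\mathbf S^4}f_i^4 ,$$
with equality for the standard anti-instanton, whose density is $|F^+|^2\equiv3$.

Since $\int f_i^4\to8\pi^2=3\,\mathrm{vol}(\mathbf S^4)$, the sequence $(f_i)$ is extremising for the sharp Sobolev inequality
$$\int\big(|\mathrm df|^2+2f^2\big)\ge2\,\mathrm{vol}(\mathbf S^4)^{1/2}\,\|f\|^2_{L^4}.$$
Such sequences are compact in $W^{1,2}$ modulo conformal transformations, and their limits are conformal images of constants [Lio85]. After pulling back the $A_i$ by conformal maps and passing to a subsequence, we get $f_i^4\to3$ in $L^1$. ∎

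## Appendix A

**Lemma A.1.** *Let $\Omega=\mathrm B(x,1)\times\mathbf S^1$ carry the metric $\varrho(x)^{-2}g_{\mathbf S^4}$ and the unit monopole of mass $m\in[\frac12,\frac32]$ centred at $x$. Every section $u$ of $\Lambda^+\otimes\mathrm{ad}\,E$ satisfies*
$$\int_\Omega|u|^2\le C\int_\Omega|\nabla u|^2,$$
*with $C$ independent of $x$ and $m$.*

*Proof.* Move $x$ to the origin by an isometry of $\mathbf H^3$. The metrics $(\varrho/\varrho(x))^2(g_{\mathbf H^3}+\mathrm d\theta^2)$ then form a precompact family in $C^\infty$, and their limits have constant curvature. The monopoles form a compact family.

If the inequality failed, Rellich's theorem would give a non-zero parallel section $u$ for some limiting metric and some mass. For a metric of constant curvature, the curvature of $\Lambda^+$ is self-dual. The ASD part of the identity $\mathrm d_\nabla^2u=0$ therefore says that $u$ commutes with all the values of the monopole curvature. These span $\mathfrak{su}(2)$ at the centre. So $u$ vanishes there, and hence everywhere. ∎

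**Lemma A.2.** *Let $\nabla$ be a metric connection on a Euclidean bundle of fixed rank over $\mathbf S^4$, and let $u$ be a smooth section.*

*(i) With $C$ independent of $\nabla$,*
$$\|\nabla u\|^2_{L^4}\le C\|u\|_{L^\infty}\|\nabla^2u\|_{L^2},\qquad \|\nabla^2u\|_{L^2}\le C\|\nabla^*\nabla u\|_{L^2}+C_\nabla\|u\|_{L^2}.$$

*(ii) Let $\Omega\Subset\Omega'$, and suppose that the coefficients of $\nabla$ are bounded in $C^1(\Omega')$. Assume that on $\Omega'$*
$$|\nabla^*\nabla u|\le C_0|\nabla u|^2+f,\qquad \|u\|_{L^\infty}+\|f\|_{L^2}\le\eta' .$$
*If $\eta'$ is small, then $\|\nabla u\|_{L^4(\Omega)}\le C'\eta'$. The smallness condition and $C'$ depend only on $\Omega$, $\Omega'$, $C_0$ and the bound on the coefficients.*

*Proof.* Let $\zeta$ be a cut-off. Integrating by parts and using the Cauchy–Schwarz inequality, we get
$$\int\zeta^4|\nabla u|^4\le C\|u\|^2_{L^\infty}\int\big(\zeta^4|\nabla^2u|^2+\zeta^2|\mathrm d\zeta|^2|\nabla u|^2\big). \tag{A.1}$$
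With $\zeta=1$, this is the first inequality of (i). The second follows by commuting derivatives, since the curvature only enters terms of lower order.

For (ii), take $\zeta$ supported in $\Omega'$ and equal to $1$ on $\Omega$. The interior elliptic estimate bounds the integral on the right of (A.1) by
$$C'\int\zeta^4|\nabla^*\nabla u|^2+C'\int_{\Omega'}|u|^2 .$$
Hence
$$\int\zeta^4|\nabla u|^4\le C'\eta'^2\Big(\int\zeta^4|\nabla u|^4+\eta'^2\Big),$$
and the first term on the right can be absorbed. ∎
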